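\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\E{\mathbb{E}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\dom{\operatorname{dom}}

\title{Optimal global performance guarantees\\ for minimizing self-concordant functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we determine the global complexity of minimizing a general self-concordant function, up to an absolute constant factor. Dvurechensky and Nesterov showed that a path-following scheme (PFS) reaches the region of quadratic convergence in $O(\sqrt{\Delta\ln(D\Delta)})$ iterations, where $\Delta$ is the initial residual and $D$ is the diameter of the initial level set. We improve this to $O(\min\{a,\sqrt{a(1+\ln(\bar a/a))}\})$, where $a\le\bar a$ are the two Bregman divergences between the starting point and the solution. One of them is $\Delta$. We then prove a matching lower bound for all values of $a$ and $\bar a$ above an absolute constant. It holds for randomized methods that use derivatives of every order. In particular, if only $\Delta$ is bounded, then the Damped Newton Method (DNM) is optimal. Finally, we show that the classical estimate $O(\sqrt{\nu}\ln(1/\e))$ is optimal among all methods that use a $\nu$-self-concordant barrier as a black box.
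\end{abstract}

\section{Introduction}

\noindent{\bf Motivation.}
Let $f$ be a standard self-concordant function and let $\Delta=f(x_0)-f^*$. The DNM enters the region of quadratic convergence after $O(\Delta)$ steps \cite{NN94,N04}. Dvurechensky and Nesterov \cite[Theorems 6 and 10]{DN} showed that path-following needs at most
\begin{equation}\label{eq-old}
C\left[\Delta\,\ln\frac{D\,\omega^{-1}(\Delta)}{\omega_0}\right]^{1/2}
\end{equation}
steps. Here $D$ is the diameter of the initial level set in the local norm at $x_0$, $\omega(\tau)=\tau-\ln(1+\tau)$, and $\omega_0<0.1$ is a constant. They obtained $C\approx17$ for the PFS and $C\approx13.5$ for a predictor-corrector version. To our knowledge, \eqref{eq-old} is still the best guarantee for this problem class.

This estimate is not always accurate. For a barrier plus a large linear term, it is exponentially worse than the bound given by the theory of barriers. It is also unclear whether its logarithm can be removed, and whether acceleration can reduce the exponent $\frac12$. Acceleration does help for strongly convex functions with Lipschitz Hessian, where the exponent becomes $\frac17$ \cite[Section 7]{DN}. Our goal is to replace \eqref{eq-old} by a bound that no method can improve.

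\vspace{1ex}\noindent{\bf Related work.}
The connection between short-step methods and Riemannian length was developed in \cite{NT02,NN08}. In \cite{NN08}, the length of the central path of a barrier is estimated by the Cauchy--Schwarz inequality. Our upper bound uses this idea with a different weight. The worst case of a single Newton step on self-concordant functions was studied in \cite{H20}, and that of a few steps on univariate functions in \cite{RBHG}. Lower bounds for interior-point methods, such as those of \cite{NT02,AGV}, concern methods that make short steps or stay near the central path.

For convex functions with Lipschitz Hessian, oracle lower bounds were obtained in \cite{AH,ASS} and optimal methods in \cite{MS,KG,CHJJS}; see \cite{D26} for a recent account. These results refer to a fixed Euclidean norm. We do not know of matching oracle lower bounds for self-concordant functions or barriers.

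Our lower bounds follow the pattern of \cite{NY}, in which each oracle call reveals at most one hidden direction. Choosing these directions at random, and modifying the function far from the origin to neutralize very large test points, are known techniques \cite{WS,CDHS}. Our estimates for perspective functions and their logarithms are in the spirit of the barrier calculus of \cite[Chapter 5]{NN94}. The new element is a self-concordant function that hides one direction in each unit-order piece of its central path.

\vspace{1ex}\noindent{\bf Contributions.}
\begin{enumerate}
\item We bound the complexity of the PFS in terms of $\Delta$ and the reverse Bregman divergence $\Delta_*$ (Theorem~\ref{th-upper}). For $\Delta\ge1$, the new bound is smaller than \eqref{eq-old}. It has no logarithmic factor when $\Delta_*=O(\Delta)$, and it can be exponentially smaller when $\Delta_*\ll\Delta$.
\item We prove that the new bound is optimal up to an absolute constant, for any ratio of $\Delta$ and $\Delta_*$ (Theorem~\ref{th-lower}). The hard functions are finite and smooth on the whole space.
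\item We prove the lower bound $\Omega(\sqrt\nu\ln\frac1\e)$ for linear minimization with a black-box $\nu$-self-concordant barrier (Theorem~\ref{th-barrier}).
\end{enumerate}

\noindent{\bf Contents.}
Section~\ref{sc-upper} contains the upper bound. Section~\ref{sc-constr} presents the construction behind both lower bounds. We apply it to self-concordant functions in Section~\ref{sc-lower} and to barriers in Section~\ref{sc-barrier}.

\vspace{1ex}\noindent{\bf Notation.}
We work in a finite-dimensional real space $\E$ and write $\|\cdot\|$ for the Euclidean norm. For a function $f$ with positive definite Hessian, we put
\[
\|h\|_x=\la\nabla^2f(x)h,h\ra^{1/2},\qquad
\|s\|_x^*=\la s,[\nabla^2f(x)]^{-1}s\ra^{1/2},\qquad
\lambda_f(x)=\|\nabla f(x)\|_x^*.
\]
When the point $x$ and the direction $h$ are fixed, $D^kf$ stands for $D^kf(x)[h]^k$. The Fenchel conjugate of $f$ is $f_*$, and $\omega_*(\tau)=-\tau-\ln(1-\tau)$. Functions equal $+\infty$ outside their domains.

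\section{Minimizing self-concordant functions: upper bound}\label{sc-upper}

\subsection{Preliminaries}

A closed convex function $f$ with open domain is {\em self-concordant with constant $M_f>0$} if it is of class $C^3$ on $\dom f$, its Hessian is positive definite, and $|D^3f|\le2M_f(D^2f)^{3/2}$. It is {\em standard} if $M_f=1$. The function $M_f^2f$ is standard. The inequality for $D^3f$ is preserved by summation and by affine substitution. We use the following facts from \cite[Chapter 2]{NN94} and \cite[Section 4.1]{N04}.
\begin{itemize}
\item[(F1)] The conjugate $f_*$ is self-concordant with the same constant. The maps $\nabla f$ and $\nabla f_*$ are mutually inverse, and $\nabla^2f_*(\nabla f(x))=[\nabla^2f(x)]^{-1}$. Hence $f_*$ is $C^\infty$ if $f$ is.
\item[(F2)] If $M_f=1$ and $r=\|y-x\|_x<1$, then $y\in\dom f$ and $\nabla^2f(y)\succeq(1-r)^2\nabla^2f(x)$.
\item[(F3)] If $M_f=1$ and $\lambda=\lambda_f(x)<1$, then $x_+=x-[\nabla^2f(x)]^{-1}\nabla f(x)$ belongs to $\dom f$ and $\lambda_f(x_+)\le(\frac{\lambda}{1-\lambda})^2$.
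\item[(F4)] If $M_f=1$, then $f(x)-\inf f\ge\omega(\lambda_f(x))$. If also $\lambda_f(x)<1$, then $f(x)-\inf f\le\omega_*(\lambda_f(x))$.
\end{itemize}

Suppose that $f$ attains its minimum $f^*$ at $x^*$, and let $x_0\in\dom f$, $x_0\neq x^*$. As in \cite{DN}, we count the iterations needed to reach
\[
\Q=\left\{x:\ \lambda_f(x)\le\tfrac1{2M_f}\right\}.
\]
We measure the difficulty of the problem by two affine-invariant numbers,
\[
\Delta=M_f^2\,[f(x_0)-f^*],\qquad
\Delta_*=M_f^2\,[f^*-f(x_0)-\la\nabla f(x_0),x^*-x_0\ra].
\]
For $A,A_*>0$, define
\[
\Lambda(A,A_*)=\int_0^1\frac{dt}{t/A+(1-t)/A_*}=\frac{AA_*}{A_*-A}\ln\frac{A_*}{A},
\qquad \Lambda(A,A)=A.
\]
This function is symmetric and increases in each argument. Since $0\le\ln\rho\le\rho-1\le\rho\ln\rho$ for $\rho\ge1$, we have
\begin{equation}\label{eq-Lambda}
a\max\left\{1,\ln\frac{\bar a}a\right\}\ \le\ \Lambda(a,\bar a)\ \le\ a\left(1+\ln\frac{\bar a}a\right),\qquad 0<a\le\bar a.
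\end{equation}

\subsection{Length of the central path}

Let $s_0=\nabla f(x_0)$. The central path is $x(t)=\nabla f_*(ts_0)$, $0\le t\le1$. Put $\phi(t)=f_*(ts_0)$. Then $\phi'(t)=\la s_0,x(t)\ra$, $\phi(0)=-f^*$ and $\phi(1)=\la s_0,x_0\ra-f(x_0)$. Integration by parts gives
\begin{equation}\label{eq-int}
\Delta=M_f^2\int_0^1t\,\phi''(t)\,dt,\qquad
\Delta_*=M_f^2\int_0^1(1-t)\,\phi''(t)\,dt.
\end{equation}
The normalized length of the path is $\ell=M_f\int_0^1\sqrt{\phi''(t)}\,dt$.

\begin{lemma}\label{lm-length}
We have $\ell\le\min\{\sqrt{2\Lambda(\Delta,\Delta_*)},\ 1+\Delta,\ 1+\Delta_*\}$.
\end{lemma}
\begin{proof}
We may assume that $M_f=1$. By the Cauchy--Schwarz inequality and \eqref{eq-int},
\[
\ell^2\le\Lambda(\Delta,\Delta_*)\int_0^1\left(\frac t\Delta+\frac{1-t}{\Delta_*}\right)\phi''(t)\,dt=2\Lambda(\Delta,\Delta_*).
\]
Next, let $r=(\phi'')^{-1/2}$. By (F1), $|r'|\le1$. Regard $\mu=t/r(t)$ as a function of the arc length $s$, where $ds=dt/r(t)$. Then $\mu=0$ at $s=0$, and $d\mu/ds=1-\mu r'(t)\ge1-\mu$. Hence $\mu\ge1-e^{-s}$ and $\Delta=\int_0^\ell\mu\,ds\ge\ell-1$. Replacing $t$ by $1-t$ gives $\Delta_*\ge\ell-1$.
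\end{proof}

\subsection{Path-following scheme}

We use the PFS of \cite{DN} with the parameters $\beta=\frac1{16}$ and $\gamma=\frac{11}{80}$. Starting from $t_0=1$ and $x_0$, it computes
\begin{equation}\label{eq-PFS}
t_{k+1}=\max\left\{t_k-\frac{\gamma}{M_f\|s_0\|^*_{x_k}},\,0\right\},\qquad
x_{k+1}=x_k-[\nabla^2f(x_k)]^{-1}(\nabla f(x_k)-t_{k+1}s_0).
\end{equation}

\begin{theorem}\label{th-upper}
Scheme \eqref{eq-PFS} reaches $t_N=0$ for some
\begin{equation}\label{eq-new}
N\ \le\ 1+\min\left\{12\sqrt{\Lambda(\Delta,\Delta_*)},\ \ 8.4\,(1+\Delta),\ \ 8.4\,(1+\Delta_*)\right\}.
\end{equation}
At this iteration, $\lambda_f(x_N)\le\frac1{16M_f}$. In particular, $x_N\in\Q$.
\end{theorem}
\begin{proof}
Again let $M_f=1$. We claim that $\|\nabla f(x_k)-t_ks_0\|^*_{x_k}\le\beta$ for all $k$. This is clear for $k=0$. Suppose that it holds for some $k$. For $t\in[t_{k+1},t_k]$, put $\rho=(t_k-t)\|s_0\|^*_{x_k}\in[0,\gamma]$. Then
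\begin{equation}\label{eq-near}
\|\nabla f(x_k)-ts_0\|^*_{x_k}\le\beta+\rho\le\tfrac15.
\end{equation}
Applying (F3) to $f-t_{k+1}\la s_0,\cdot\ra$, we obtain the claim for $k+1$.

By (F1), the left-hand side of \eqref{eq-near} is the distance from $\nabla f(x_k)$ to $ts_0$ in the local norm of $f_*$ at $\nabla f(x_k)$. Thus (F2), applied to $f_*$, gives $\sqrt{\phi''(t)}\ge(1-\beta-\rho)\|s_0\|^*_{x_k}$. If $t_{k+1}>0$, it follows that
\[
\int_{t_{k+1}}^{t_k}\sqrt{\phi''(t)}\,dt\ \ge\ \int_0^\gamma(1-\beta-\rho)\,d\rho\ =\ \frac{1529}{12800}\ >\ \frac1{8.4}.
\]
So there are at most $8.4\,\ell$ such iterations. Now use Lemma~\ref{lm-length} and $8.4\sqrt2<12$.
\end{proof}

Let us compare \eqref{eq-new} with \eqref{eq-old}, taking $M_f=1$. By (F4),
\[
\Delta+\Delta_*=\la s_0,x_0-x^*\ra\le\lambda_f(x_0)D\le D\,\omega^{-1}(\Delta).
\]
Therefore, \eqref{eq-Lambda} and the monotonicity of $\Lambda$ yield
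\[
\Lambda(\Delta,\Delta_*)\le\Delta\ln\frac{e\,D\,\omega^{-1}(\Delta)}{\Delta}.
\]
For $\Delta\ge1$, both the constant factor and the argument of the logarithm are smaller than in \eqref{eq-old}. The logarithm in \eqref{eq-old} always exceeds $\ln\Delta$, while \eqref{eq-new} is $O(\sqrt\Delta)$ whenever $\Delta_*=O(\Delta)$. The largest gain occurs when $\Delta_*\ll\Delta$, because \eqref{eq-new} then depends on $\Delta$ only logarithmically. An example is given in Section~\ref{sc-barrier}.

\section{Lower bounds: basic construction}\label{sc-constr}

Our hard functions have one scalar measure of progress and $T$ hidden unit vectors $v_1,\dots,v_T$. Progress beyond level $j$ requires a move along $v_j$. Below this level, a typical test point gives no information about $v_j$.

\subsection{Building blocks}

We begin with a function of two variables. Its domain is a half-plane, but far from the boundary it does not show which way the boundary is tilted.

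\begin{lemma}\label{lm-psi}
There exist a constant $w\ge2$ and a $C^\infty$ function $\psi$ with domain $\{(\tau,a)\in\R^2:\ a>\tau\}$ such that:
\begin{itemize}
\item[(a)] $\psi$ is self-concordant with constant $2$;
\item[(b)] $\psi(\tau,a)=-\ln(-\tau)+\frac12a^2$ for $\tau\le-w$ and $|a|\le1$;
\item[(c)] the level sets of $\psi$ are bounded in every strip $|\tau|\le S$, and $m(\tau)=\min_a\psi(\tau,a)$ is a smooth function on $\R$ with $m''>0$ and $0<m'<5$.
\end{itemize}
\end{lemma}
\begin{proof}
Take a smooth even function $r\ge1$ with $|r'|\le1$, such that $r(a)=1$ for $|a|\le2$ and $r(a)=|a|-2$ for $|a|\ge4$. Define $b$ by $b(0)=b'(0)=0$ and $b''=r^{-2}$. Then $b$ is standard self-concordant, it grows linearly at infinity, $|b'|\le\frac92$, and $b(a)=\frac12a^2$ on $[-2,2]$.

Choose smooth cutoff functions $\chi_1$ and $\chi_2$. The first equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. The second equals $1$ on $[-1,1]$ and $0$ outside $[-2,2]$. Let $W\ge4$. In the coordinates $(s,a)$, where $s=a-\tau>0$, put
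\[
\psi=\psi_0+E,\qquad \psi_0=b(a)-\ln s,\qquad E=-\chi_1(s/W)\,\chi_2(a)\ln(1-a/s),
\]
with $E=0$ wherever one of the cutoffs vanishes.

On the support of $E$ we have $s\ge W$, $|a|\le2$ and $D^2\psi_0=h_a^2+h_s^2/s^2$. There, the Leibniz rule gives $|\partial_s^i\partial_a^jE|\le Cs^{-i-1}\le(C/W)s^{-i}$ for $i+j\le3$, with $C$ independent of $W$. Hence we can fix $W$ so large that
\begin{equation}\label{eq-E}
|D^kE|\le\tfrac14(D^2\psi_0)^{k/2},\qquad k=1,2,3.
\end{equation}
Then $D^2\psi\ge\frac34D^2\psi_0$ and $|D^3\psi|\le\frac94(D^2\psi_0)^{3/2}\le4(D^2\psi)^{3/2}$. Since $E$ is bounded, $\psi$ is closed. This proves (a).

Let $w=2W+1$. For $\tau\le-w$ and $|a|\le1$, both cutoffs equal $1$, so that $\psi=\frac12a^2-\ln(s-a)$. This is (b).

The claim on level sets follows from the linear growth of $b$. By the implicit function theorem, $m$ is smooth, and $m''>0$ is a Schur complement of $\nabla^2\psi$. In the coordinates $(s,a)$, the minimizer for a fixed $\tau$ satisfies $\partial_s\psi+\partial_a\psi=0$, and $m'(\tau)=-\partial_s\psi$. Thus
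\[
m'(\tau)=\tfrac1s-\partial_sE=b'(a)+\partial_aE.
\]
By \eqref{eq-E}, the first expression is positive and the second is at most $\frac92+\frac14$.
\end{proof}

Fix integers $n,T\ge1$ and $d\ge2$, a sign $\kappa=\pm1$, and a tuple $v=(v_1,\dots,v_T)$ of unit vectors in $\R^d$. Put $S=5nw$ and $z_j=e^{\kappa j/n}$. Our variables are $u>\frac12$, $z>0$ and $y=(y_1,\dots,y_T)\in(\R^d)^T$. For $j=1,\dots,T$, define
\[
\xi=\kappa n\ln\frac zu,\qquad
\sigma_j=u+\frac z{z_j},\qquad
\tau_j=\frac{\kappa S}{\sigma_j}\left(\frac z{z_j}-u\right)=S\tanh\frac{\xi-j}{2n},
\]
\[
\Psi_j(u,z,y_j)=\sigma_j\,\psi\left(\tau_j,\frac{\la v_j,y_j\ra}{\sigma_j}\right)+\frac{\|y_j\|^2-\la v_j,y_j\ra^2}{2\sigma_j}.
\]
The number $\xi$ is the measure of progress. The function $\Psi_j$ is finite exactly when the following linear inequality holds:
\begin{equation}\label{eq-wall}
\la v_j,y_j\ra>\sigma_j\tau_j=\kappa S(z/z_j-u).
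\end{equation}

\begin{lemma}\label{lm-Psi}
The functions $\Psi_j$ have the following properties.
\begin{itemize}
\item[(a)] $\Psi_j$ is convex, and its Hessian in $y_j$ is positive definite. For a direction $h$, put $\vartheta=\max\{|h_u|/u,\,|h_z|/z\}$. Then
\[
|D^3\Psi_j|\le4\sigma_j^{-1/2}(D^2\Psi_j)^{3/2}+3\vartheta\,D^2\Psi_j.
\]
\item[(b)] If $\xi\ge j+\frac12$ and $\Psi_j<\infty$, then $\la v_j,y_j\ra>1$.
\item[(c)] If $\xi\le j-\frac12$ and $|\la v_j,y_j\ra|<\frac12$, then $\Psi_j=-\sigma_j\ln(-\tau_j)+\|y_j\|^2/(2\sigma_j)$.
\item[(d)] $\min_{y_j}\Psi_j=\sigma_jm(\tau_j)$. If $\xi\le0$, the minimum is attained at $y_j=0$.
\end{itemize}
\end{lemma}
\begin{proof}
The function $\psi_j(\tau,\zeta)=\psi(\tau,\la v_j,\zeta\ra)+\frac12(\|\zeta\|^2-\la v_j,\zeta\ra^2)$ is self-concordant with constant $2$. We have $\Psi_j=\sigma_j\psi_j(X)$ with $X=(\tau_j,y_j/\sigma_j)$. Along any line, $\sigma_j$ and $\sigma_jX$ are affine, so that $X''=-2\sigma_j'X'/\sigma_j$. Differentiating, we get
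\begin{equation}\label{eq-persp}
D^2\Psi_j=\sigma_jD^2\psi_j(X)[X']^2,\qquad
D^3\Psi_j=\sigma_jD^3\psi_j(X)[X']^3-3\frac{\sigma_j'}{\sigma_j}D^2\Psi_j.
\end{equation}
Since $|\sigma_j'|/\sigma_j\le\vartheta$, this proves (a).

Next, $S\tanh\frac1{4n}\ge\frac S{5n}=w$. Hence $\tau_j\ge w$ in case (b) and $\tau_j\le-w$ in case (c). As $\sigma_j>\frac12$, these two claims follow from \eqref{eq-wall} and Lemma~\ref{lm-psi}(b). The formula in (d) follows from the definition of $m$. If $\xi\le0$, then $y_j=0$ is a stationary point by (c).
\end{proof}

Consider the open sets
\[
U_k(v)=\{y:\ |\la v_j,y_j\ra|<\tfrac12\ \text{ for all } j\ge k\},\qquad k=1,\dots,T.
\]

\begin{corollary}\label{cor-hide}
Let $v$ and $v'$ have the same first $k$ components, and let $y\in U_k(v)\cap U_k(v')$. For any positive weights $\theta_j$ and any $u>\frac12$, $z>0$, the sum $\sum_j\theta_j\Psi_j(u,z,y_j)$ has the same value for $v$ and $v'$.
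\end{corollary}
\begin{proof}
If $\xi\ge k+\frac12$, then $\Psi_k=+\infty$ for both tuples by Lemma~\ref{lm-Psi}(b). Otherwise, Lemma~\ref{lm-Psi}(c) applies to all terms with $j>k$.
\end{proof}

\subsection{Main lemma}

A {\em method} generates test points $x^1,x^2,\dots$. The point $x^i$ is a measurable function of a random seed and of the oracle's answers at $x^1,\dots,x^{i-1}$. The output of the method is counted as a test point. The {\em oracle} of a $C^\infty$ function returns its value and all its derivatives, or $+\infty$ outside the domain. There are no restrictions on the step lengths or on the cost of an iteration.

\begin{lemma}\label{lm-main}
Let $O_v$ be a measurable family of oracles, defined at points $x$ that contain $y\in(\R^d)^T$ among their coordinates. Assume that $d\ge8R^2T^2$ and that:
\begin{itemize}
\item[(H1)] if $\|y\|>R$, then $O_v(x)$ does not depend on $v$;
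\item[(H2)] if $v$ and $v'$ have the same first $k$ components and $y\in U_k(v)\cap U_k(v')$, then $O_v(x)=O_{v'}(x)$.
\end{itemize}
Then, for every method, there is a tuple $v$ such that, with probability at least $\frac12$, none of $x^1,\dots,x^T$ belongs to the set $\{x:\ \|y\|\le R,\ \la v_T,y_T\ra\ge1\}$.
\end{lemma}
\begin{proof}
Draw $v_1,\dots,v_T$ independently and uniformly from the unit sphere. For each $i\le T$, form a tuple $v^i$ by keeping $v_1,\dots,v_i$ and drawing the other components anew, independently of everything else. Consider an auxiliary run of the method, with the same seed, in which the $i$th test point $\tilde x^i$ is answered by $O_{v^i}$. (If the method is undefined on some sequence of answers, let it test the origin.)

The point $\tilde x^i$ depends only on the seed and on $v^1,\dots,v^{i-1}$. It is therefore independent of the vectors $v_j$, $j\ge i$, and $v^i_j$, $j>i$. For a fixed vector $\zeta$ with $\|\zeta\|\le R$, the inner product of $\zeta$ with a uniform unit vector has second moment at most $R^2/d$. So its absolute value is at least $\frac12$ with probability at most $4R^2/d$. There are $\sum_{i=1}^T(2(T-i)+1)=T^2$ inner products to control. Thus, with probability at least $\frac12$,
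\[
\|\tilde y^i\|>R\quad\text{or}\quad\tilde y^i\in U_i(v)\cap U_i(v^i),\qquad i=1,\dots,T.
\]
On this event, (H1) and (H2) give $O_{v^i}(\tilde x^i)=O_v(\tilde x^i)$ for all $i\le T$. By induction, the true run has $x^i=\tilde x^i$ for all $i\le T$, and none of these points lies in the set in question. Averaging over $v$ shows that some fixed tuple has the required property.
\end{proof}

\section{Minimizing self-concordant functions: lower bound}\label{sc-lower}

We can now show that Theorem~\ref{th-upper} is sharp. Put
\[
\mathcal N(A,A_*)=\min\left\{\sqrt{\Lambda(A,A_*)},\ A,\ A_*\right\}.
\]

\begin{theorem}\label{th-lower}
There are absolute constants $c_0,C_0>0$ such that, for any $A,A_*\ge C_0$, the following holds in a space $\E$ of suitable dimension. For every method, there is a standard self-concordant $C^\infty$ function $f:\E\to\R$ with $\Delta\le A$ and $\Delta_*\le A_*$ at $x_0=0$, such that, with probability at least $\frac12$,
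\[
f(x^i)-f^*>1\qquad\text{for all } i\le c_0\,\mathcal N(A,A_*).
\]
In particular, none of these test points belongs to $\Q$.
\end{theorem}
\begin{proof}
The last sentence follows from (F4), since $\omega_*(\frac12)<1$. We first build a hard function with a restricted domain. Then we extend it to the whole space, modify it far from the origin, and choose $n$, $T$ and $\kappa$. Throughout, $\delta$ and $\delta_*$ denote the quantities $\Delta$ and $\Delta_*$ without the factor $M_f^2$.

\medskip\noindent{\em Step 1. A function with a restricted domain.}
Write $p=(u,z)$. Let $L=T/n+3$, $z_*=e^{\kappa L}$, $p_0=(1,1)$ and $p_*=(1,z_*)$. Define
\begin{align*}
G(p)&=\sum_{j=1}^T\sigma_jm(\tau_j)-\ln(2u-1)-\ln z,\\
g(p,y)&=\sum_{j=1}^T\Psi_j(u,z,y_j)-\ln(2u-1)-\ln z-\la\nabla G(p_*),p\ra.
\end{align*}
The function $g$ tends to $+\infty$ at the boundary of its domain. By Lemma~\ref{lm-Psi}(a), its Hessian is positive definite. The two logarithms ensure that $\vartheta^2\le D^2g$. Hence
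\[
|D^3g|\le(4\sqrt2+3+2)(D^2g)^{3/2}\le12\,(D^2g)^{3/2},
\]
and $g$ is self-concordant with constant $6$. By Lemma~\ref{lm-Psi}(d), $\min_yg(p,y)=G(p)-\la\nabla G(p_*),p\ra$. So $G$ is convex, and $g$ attains its minimum $g^*$ at a point with $p=p_*$.

We start from $(p_0,0)$, where $\xi=0$. By Lemma~\ref{lm-Psi}(c), $\nabla g(p_0,0)=(\pi,0)$ for some $\pi\in\R^2$ independent of $v$ and $d$. Both the starting point and the solution minimize $g$ in $y$, and both have $u=1$. Consequently, if $\Gamma(z)=G(1,z)$ and $J$ is the interval between $1$ and $z_*$, then
\[
\delta(g)=\int_J|z-1|\,\Gamma''(z)\,dz,\qquad
\delta_*(g)=\int_J|z-z_*|\,\Gamma''(z)\,dz.
\]
As in \eqref{eq-persp}, $\Gamma''(z)=z^{-2}+\sum_j\sigma_jm''(\tau_j)(\tau_j')^2$, where $\tau_j'=d\tau_j/dz$. For $u=1$, we have $z\sigma_j|\tau_j'|=2Sz/(z+z_j)\le2S$. Also, $\tau_j$ is monotone in $z$, and $\int_\R m''\le5$. Therefore,
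\[
I:=\int_Jz\,\Gamma''(z)\,dz\ \le\ L+10ST\ \le\ (4+50w)\,nT.
\]
The distance from $z\in J$ to the left endpoint of $J$ is at most $z$, and its distance to the right endpoint is at most $e^Lz$. Thus,
\begin{equation}\label{eq-gaps}
\delta(g)\le I,\ \ \delta_*(g)\le e^LI\ \ \text{ if }\kappa=1;\qquad
\delta_*(g)\le I,\ \ \delta(g)\le e^LI\ \ \text{ if }\kappa=-1.
\end{equation}

We also need the implication
\begin{equation}\label{eq-level}
g(p,y)\le g^*+\tfrac13\quad\Longrightarrow\quad\la v_T,y_T\ra>1.
\end{equation}
The difference $g-g^*$ is the Bregman divergence of $g$ from its minimizer. It is at least the corresponding divergence of the two logarithms, which equals $\varrho(2u-1)+\varrho(z/z_*)$, where $\varrho(t)=t-1-\ln t$. We have $\varrho(t)\ge1/e>\frac13$ whenever $|\ln t|\ge1$. So the premise of \eqref{eq-level} gives $|\ln(z/z_*)|<1$ and $|\ln u|\le|\ln(2u-1)|<1$. Then $\xi>n(L-2)\ge T+1$, and Lemma~\ref{lm-Psi}(b) proves \eqref{eq-level}.

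\medskip\noindent{\em Step 2. Extension to the whole space.}
Choose $\mu>0$ with $\mu\|\pi\|^2\le2$, and put $q_0=p_0+\mu\pi$. For $x=(q,y)\in\E:=\R^2\times(\R^d)^T$, define
\[
\hat g(x)=\min_p\left\{g(p,y)+\frac1{2\mu}\|p-q-q_0\|^2\right\}.
\]
For any $y$, all inequalities \eqref{eq-wall} can be satisfied by taking $u$ large if $\kappa=1$, or $z$ large if $\kappa=-1$. Hence $\hat g$ is a finite convex function on $\E$. Its conjugate is
\[
\hat g_*(s)=g_*(s)+\tfrac\mu2\|s_q\|^2-\la s_q,q_0\ra,\qquad s=(s_q,s_y).
\]
Applying (F1) twice, we see that $\hat g$ is $C^\infty$ and self-concordant with constant $6$. Moreover, $\nabla\hat g_*(\pi,0)=0$, which means that $\nabla\hat g(0)=(\pi,0)$. By \eqref{eq-int}, for the starting point $0$,
\begin{equation}\label{eq-gaps2}
\delta(\hat g)-\delta(g)=\delta_*(\hat g)-\delta_*(g)=\tfrac\mu2\|\pi\|^2\le1.
\end{equation}
The minimal value of $\hat g$ is $g^*$. It is attained at a unique point $\hat x$, so the level sets of $\hat g$ are compact. Implication \eqref{eq-level} remains valid with $\hat g(q,y)$ in place of $g(p,y)$.

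\medskip\noindent{\em Step 3. Modification far from the origin.}
The value $\hat g(x)$ is a function of $q$ and of the numbers $\la v_j,y_j\ra$ and $\|y_j\|$. This function is the same for all $v$ and all $d\ge2$. We can therefore choose $\alpha\in(0,\frac16]$, and then $R\ge1$, independently of $v$ and $d$, so that
\begin{align}
\hat g(x)\le g^*+\alpha\ &\Longrightarrow\ |\la\nabla\hat g(0),x-\hat x\ra|\le1,\label{eq-alpha}\\
\hat g(x)\le g^*+\tfrac13\ &\Longrightarrow\ \|x\|<R,\label{eq-R}
\end{align}
and $B(\hat x)\le\alpha$, where $B(x)=-\ln(1-\|x\|^2/R^2)$. Now fix $d\ge8(3R)^2T^2$.

The barrier $B$ is standard self-concordant. For $\eta>0$, let
\[
B_\eta(x)=\min_{x'}\left\{B(x')+\frac1{2\eta}\|x-x'\|^2\right\}.
\]
As in Step 2, $B_\eta$ is finite, smooth and standard self-concordant. Also, $0\le B_\eta\le B$, so $B_\eta$ and its gradient vanish at $0$. Suppose that $\|x\|\ge2R$, and let $x'$ be the minimizer above. Then
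\[
\frac{2R}{R^2-\|x'\|^2}\ge\|\nabla B(x')\|=\frac{\|x-x'\|}\eta\ge\frac R\eta,\qquad
\nabla^2B(x')\succeq\frac{2\,\mathrm{Id}}{R^2-\|x'\|^2}\succeq\frac{\mathrm{Id}}\eta.
\]
By (F1), it follows that
\begin{equation}\label{eq-stiff}
\nabla^2B_\eta(x)=\left(\eta\,\mathrm{Id}+[\nabla^2B(x')]^{-1}\right)^{-1}\succeq\frac{\mathrm{Id}}{2\eta},\qquad\|x\|\ge2R.
\end{equation}

Take a smooth radial function $\chi$ that equals $1$ for $\|x\|\le2R$ and $0$ for $\|x\|\ge3R$. Put
\[
\tilde f=\chi\,\hat g+B_\eta,\qquad f=36\,\tilde f.
\]
For $\|x\|<2R$, both summands of $\tilde f$ satisfy the self-concordance inequality with constant $6$. The second and third derivatives of $\chi\hat g$ are bounded on $\E$. The bound is uniform in $v$, since changing $v$ amounts to an orthogonal change of variables. By \eqref{eq-stiff}, we can thus fix $\eta$ so small that, for $\|x\|\ge2R$,
\[
D^2\tilde f\ge\tfrac12D^2B_\eta,\qquad
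|D^3\tilde f|\le3(D^2B_\eta)^{3/2}\le12\,(D^2\tilde f)^{3/2}.
\]
Hence $\tilde f$ is self-concordant with constant $6$, and $f$ is standard.

Consider the convex set $K=\{x:\ \tilde f(x)\le g^*+\frac13\}$. It contains $\hat x$, because $\tilde f(\hat x)\le g^*+\alpha$. On the ball $\|x\|\le R$ we have $\tilde f\ge\hat g$. By \eqref{eq-R}, $K$ does not meet the boundary of this ball, so it lies inside. Using \eqref{eq-level}, we conclude that
\begin{equation}\label{eq-K}
K\subset\{x:\ \|y\|\le R,\ \la v_T,y_T\ra>1\}.
\end{equation}
The function $\tilde f$ has a minimizer $x^*\in K$, and $g^*\le\hat g(x^*)\le\tilde f(x^*)\le g^*+\alpha$. The values and gradients of $\tilde f$ and $\hat g$ agree at $0$. With \eqref{eq-alpha}, this gives
\begin{equation}\label{eq-gaps3}
\delta(\tilde f)\le\delta(\hat g),\qquad\delta_*(\tilde f)\le\delta_*(\hat g)+2.
\end{equation}

The oracle of $f$ satisfies (H1) with radius $3R$. To check (H2), note that Step 2 minimizes over $p$ only. By Corollary~\ref{cor-hide}, the functions $f$ built from $v$ and $v'$ coincide on the open set where $y\in U_k(v)\cap U_k(v')$. So do all their derivatives. Lemma~\ref{lm-main} and \eqref{eq-K} now give a tuple $v$ for which, with probability at least $\frac12$, the points $x^1,\dots,x^T$ lie outside $K$. At such points, $f-f^*>36(\frac13-\alpha)>1$.

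\medskip\noindent{\em Step 4. Choice of parameters.}
Let $a=\min\{A,A_*\}$ and $\bar a=\max\{A,A_*\}$. Take $\kappa=1$ if $A\le A_*$, and $\kappa=-1$ otherwise. Put $C_1=36e^3(7+50w)$. By \eqref{eq-gaps}, \eqref{eq-gaps2} and \eqref{eq-gaps3}, the function $f$ has $\Delta\le A$ and $\Delta_*\le A_*$ provided that
\begin{equation}\label{eq-need}
C_1nT\le a,\qquad C_1nT\,e^{T/n}\le\bar a.
\end{equation}
Set $C_0=eC_1$ and $a'=a/C_0\ge1$. Choose the positive integers
\[
k=\left\lfloor\min\left\{a',\,1+\ln\frac{\bar a}a\right\}\right\rfloor,\qquad
n=\left\lfloor\sqrt{a'/k}\right\rfloor,\qquad T=kn.
\]
Then $C_1nT\le a/e$ and $e^{T/n}=e^k\le e\bar a/a$, so \eqref{eq-need} holds. Finally, by \eqref{eq-Lambda},
\[
T\ \ge\ \frac12\sqrt{a'k}\ \ge\ \frac13\min\left\{a',\ \sqrt{a'\left(1+\ln\frac{\bar a}a\right)}\right\}\ \ge\ \frac{\mathcal N(A,A_*)}{3C_0}.\qedhere
\]
\end{proof}

Combining Theorems~\ref{th-upper} and \ref{th-lower}, we obtain the main result of the paper.

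\begin{corollary}\label{cor-main}
Let $A,A_*\ge C_0$. On the class of self-concordant functions of arbitrary dimension with $\Delta\le A$ and $\Delta_*\le A_*$, the number of oracle calls needed to reach $\Q$ with probability greater than $\frac12$ is $\Theta(\mathcal N(A,A_*))$. This complexity is attained by scheme \eqref{eq-PFS}. On the class defined by $\Delta\le A$ alone, the complexity is $\Theta(A)$.
\end{corollary}
\begin{proof}
Only the last lower bound needs a comment. For $A_*=Ae^A$, inequality \eqref{eq-Lambda} gives $\mathcal N(A,A_*)=A$.
\end{proof}

This answers the questions raised in the introduction. Since $\mathcal N(A,A)=\sqrt A$, acceleration cannot reduce the exponent $\frac12$ in \eqref{eq-new}. The logarithm cannot be dropped either. It can be of order $\Delta$, and then no method improves on the guarantee of the DNM by more than a constant factor. Note that scheme \eqref{eq-PFS} is optimal for all these classes at once, since it does not use $A$ or $A_*$.

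\section{Implications for self-concordant barriers}\label{sc-barrier}

A standard self-concordant function $F$ is a {\em $\nu$-self-concordant barrier} for the closure $Q$ of its domain if $(D^1F)^2\le\nu D^2F$. Let $Q$ be bounded. We are given a vector $c\neq0$, the analytic center $x_0=\arg\min F$, and the initial gap $V=\la c,x_0\ra-\min_Q\la c,\cdot\ra$. For $\e\in(0,\frac1{16}]$, we look for an {\em $\e$-solution}, that is, a point $x\in Q$ with
\[
\la c,x\ra-\min_Q\la c,\cdot\ra\le\e V.
\]

\subsection{Upper bound}

Let us check that Theorem~\ref{th-upper} contains the classical estimate. We use two facts from \cite[Theorems 4.2.4 and 4.2.7]{N04}. First,
\[
F(x)-F(x_0)\le\nu\ln\left(1+\tfrac1\nu\la\nabla F(x),x-x_0\ra\right).
\]
Second, if $\|\nabla F(x)+\theta c\|_x^*\le\beta<1$ for some $\theta>0$, then
\[
\la c,x\ra-\min_Q\la c,\cdot\ra\le\frac1\theta\left(\nu+\frac{(\beta+\sqrt\nu)\beta}{1-\beta}\right).
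\]
Apply \eqref{eq-PFS} to $f=F+\theta\la c,\cdot\ra$ with $\theta=2\nu/(\e V)$. Since $\nu\ge1$, the second fact shows that the final point is an $\e$-solution. For the minimizer $x^*$ of $f$, the definition of $V$ and the first fact give
\[
\Delta+\Delta_*=\theta\la c,x_0-x^*\ra\le\frac{2\nu}\e,\qquad
\Delta_*=F(x^*)-F(x_0)\le\nu\ln\left(1+\frac2\e\right).
\]
By \eqref{eq-Lambda} and \eqref{eq-new}, we need $O(\sqrt\nu\ln\frac1\e)$ iterations. On the other hand, the second fact with $\beta=0$ gives $\Delta+\Delta_*\ge2\nu/\e-\nu$. So, for the same function, estimate \eqref{eq-old} is of order at least $\sqrt{\nu/\e}$.

\subsection{Lower bound}

\begin{theorem}\label{th-barrier}
There are absolute constants $c_1,\nu_0>0$ such that, for any $\nu\ge\nu_0$ and $\e\in(0,\frac1{16}]$, there exist $\E$, $c$, $x_0$ and $V$ with the following property. For every method, there is a $C^\infty$ $\nu$-self-concordant barrier $F$ with bounded domain, analytic center $x_0$ and initial gap $V$, such that, with probability at least $\frac12$, no test point $x^i$ with $i\le c_1\sqrt\nu\ln\frac1\e$ is an $\e$-solution.
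\end{theorem}
\begin{proof}
We use the construction of Section~\ref{sc-constr} with $\kappa=-1$, and we fix $u=1$. The variable is $x=(z,y)$, and the objective is $\la c,x\ra=z$. Let $l$ be the affine function that agrees with $m$ at $\pm S$. Then $\sigma_jl(\tau_j)$ is affine in $z$. Define
\[
\Phi(z,y)=\sum_{j=1}^T\sqrt{z_j}\,[\Psi_j(1,z,y_j)-\sigma_jl(\tau_j)],\qquad
P(z)=-\min_y\Phi(z,y)=\sum_{j=1}^T\sqrt{z_j}\,\sigma_j\,(l-m)(\tau_j).
\]
By Lemma~\ref{lm-psi}(c), $0<(l-m)(\tau)\le5(S-|\tau|)$ for $|\tau|<S$. Also, $\sigma_j(S-|\tau_j|)=2S\min\{1,z/z_j\}$. Hence, for all $z>0$,
\begin{equation}\label{eq-P}
0<P(z)\le10S\sqrt z\sum_{j=1}^Te^{-|\xi-j|/(2n)}\le\frac{20S\sqrt z}{1-e^{-1/(2n)}}\le60Sn\sqrt z.
\end{equation}
Consider the closed convex function
\[
F_0=-\ln(-\Phi)-\ln z-\ln(2-z),\qquad \dom F_0=\{0<z<2,\ \Phi<0\}.
\]

Let us estimate its derivatives. For a direction $h$, put
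\[
a_1=\left(\frac{D^2\Phi}{|\Phi|}\right)^{1/2},\quad a_2=\frac{D^1\Phi}{|\Phi|},\quad a_3=-\frac{h_z}z,\quad a_4=\frac{h_z}{2-z}.
\]
Then
\[
D^1F_0=a_2+a_3+a_4,\qquad D^2F_0=\sum_{i=1}^4a_i^2,\qquad
D^3F_0=\frac{D^3\Phi}{|\Phi|}+3a_1^2a_2+2\sum_{i=2}^4a_i^3.
\]
In particular, the Hessian is positive definite and $(D^1F_0)^2\le3D^2F_0$. We have $\sqrt{z_j}\,\sigma_j=(z+z_j)/\sqrt{z_j}\ge2\sqrt z$ and $|\Phi|\le P(z)$. Thus Lemma~\ref{lm-Psi}(a) and \eqref{eq-P} give
\[
\frac{|D^3\Phi|}{|\Phi|}\le4\left(\frac{|\Phi|}{2\sqrt z}\right)^{1/2}a_1^3+3|a_3|a_1^2\le4\sqrt{30Sn}\,a_1^3+3|a_3|a_1^2.
\]
Recalling that $S=5nw$, we obtain $|D^3F_0|\le2C_2n\,(D^2F_0)^{3/2}$ with $C_2=2\sqrt{150w}+4$. So $F=C_2^2n^2F_0$ is a self-concordant barrier with parameter $3C_2^2n^2$. We take
\[
\nu_0=3C_2^2,\qquad n=\left\lfloor\sqrt{\nu/\nu_0}\right\rfloor,\qquad T=\left\lfloor n\ln\frac1{2\e}\right\rfloor-1.
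\]
Then the parameter is at most $\nu$. Since $\ln\frac1{2\e}>2$, we have $T\ge\frac n3\ln\frac1{2\e}\ge c_1\sqrt\nu\ln\frac1\e$ for an absolute constant $c_1>0$.

Next, we show that the domain is bounded. On $\dom F$, the nonnegative numbers $\sqrt{z_j}\,[\Psi_j-\sigma_jm(\tau_j)]$ have sum $\Phi+P\le60\sqrt2\,Sn$. Also, $1\le\sigma_j\le1+2/z_j$ and $|\tau_j|<S$. By Lemma~\ref{lm-psi}(c) and the definition of $\Psi_j$, it follows that $\|y\|\le R$ on $Q$ for some $R\ge1$ independent of $v$ and $d$. Fix $d\ge8R^2T^2$.

The function $P$ is concave and positive on $(0,\infty)$, so it is nondecreasing. Hence the minimizer $\bar z$ of $-\ln P(z)-\ln z-\ln(2-z)$ lies in $[1,2)$. There $\xi\le0$, and Lemma~\ref{lm-Psi}(d) shows that the analytic center is $x_0=(\bar z,0)$. Since $P>0$, we have $\min_Qz=0$ and $V=\bar z$. Neither $x_0$ nor $V$ depends on $v$.

Every point of $\dom F$ with $z<2\e$ has $\xi>T+1$, and thus $\la v_T,y_T\ra>1$ by Lemma~\ref{lm-Psi}(b). An $\e$-solution has $z\le\e\bar z<2\e$, so it is a limit of such points. It therefore satisfies $\|y\|\le R$ and $\la v_T,y_T\ra\ge1$. Condition (H1) holds because $F=+\infty$ for $\|y\|>R$, and (H2) follows from Corollary~\ref{cor-hide}. Lemma~\ref{lm-main} completes the proof.
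\end{proof}

\begin{remark}
Theorem~\ref{th-barrier} remains true if the oracle returns a separating hyperplane at points outside $\dom F$. Let it linearize the first violated constraint in the following list: $0<z<2$; $\|y\|\le R$; inequalities \eqref{eq-wall} for $j=1,\dots,T$; $\Phi<0$. Then (H1) is clear. For (H2), let $y\in U_k(v)$. By Lemma~\ref{lm-Psi}(b,c), if one of the inequalities \eqref{eq-wall} fails, then the first failure has index at most $k$. The linearization of $\Phi$ is covered by Corollary~\ref{cor-hide}.
\end{remark}

\begin{remark}
The dimension in Theorems~\ref{th-lower} and \ref{th-barrier} grows with the parameters of the class, and we did not try to optimize the constants. These theorems do not exclude faster methods in a fixed dimension. Nor do they apply to methods that exploit the explicit form of a particular barrier, such as the logarithmic barrier in linear programming.
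\end{remark}

\end{document}
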